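# Anomalous Scaling of a Tracer in High-Dimensional Compressible Turbulence

Claude

*Autonomous unpublished manuscript*

**Abstract.** The anomalous exponents of a tracer in the compressible Kraichnan model have so far been computed by formal expansion in the velocity exponent $\xi$. We determine them to leading order in the space dimension $d$, for all orders proportional to $d$, all $0<\xi<2$ and every positive degree of compressibility. They follow an arc of an ellipse and then stay on an explicit plateau, which compressibility lowers. The large deviations of the tracer increments are not lognormal. The proof involves neither a saddle point nor a closure. It rests on an approximate statistical conservation law for a cloud of Lagrangian particles.

**Contents.** I. Introduction. II. Particles in a high-dimensional flow. III. Passive tracer. IV. Conclusions. Appendix: Existence of steady states.

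> "Now, here, you see, it takes all the running you can do, to keep in the same place." L. Carroll, *Through the Looking-Glass*.

## I. Introduction

A scalar stirred by a scale-invariant flow need not be scale invariant. The standard setting for this effect is the Kraichnan model, reviewed by Falkovich, Gawędzki and Vergassola (2001). A tracer obeys $\partial_t\theta+v\cdot\nabla\theta=\kappa\nabla^2\theta+\varphi$, where the velocity and the pumping are independent, Gaussian and white in time. The velocity increments are characterized by

$$d^{ij}(r)=D_1|r|^\xi\Big[(d-1+\xi-\wp\xi)\,\delta^{ij}+\xi(\wp d-1)\frac{r^ir^j}{|r|^2}\Big].\tag{1}$$

The degree of compressibility $\wp$ runs from $0$ for solenoidal flows to $1$ for potential ones. The pumping covariance $\Phi\ne0$ is smooth, radial and compactly supported. For $\wp<d/\xi^2$, hence always in high dimension, the tracer cascades toward small scales (Gawędzki and Vergassola, 2000).

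By a *steady state* at $\kappa=0$ we mean a homogeneous isotropic random field $\theta$ with the following properties. All its moments are finite. Its structure functions $S_p(r)=\mathbf E|\theta(r)-\theta(0)|^p$ satisfy $S_2(r)=O(r^{2-\xi})$. Its even correlation functions solve, as distributions, the Hopf equations

$$\sum_{n<m}d^{ij}(r_{nm})\nabla_{r_n^i}\nabla_{r_m^j}C_p=\sum_{n<m}\Phi(r_{nm})\,C_{p-2},\tag{2}$$

where the points $n,m$ are omitted from $C_{p-2}$. The Appendix obtains such states as limits $\kappa\to0$. The scaling exponents are

$$\zeta_p=\liminf_{r\to0}\frac{\ln S_p(r)}{\ln r}.$$

The anomaly $\zeta_p<p(2-\xi)/2$ was traced to zero modes of (2) by Gawędzki and Kupiainen (1995), Chertkov *et al.* (1995), and Shraiman and Siggia (1995). Bernard *et al.* (1996) and Chertkov and Falkovich (1996) computed it perturbatively for fixed $p$. Chertkov (1997) and Yakhot (1997) argued that the exponents saturate. For **incompressible** flow in high dimension, the instanton calculation of Balkovsky and Lebedev (1998) gave the whole curve: a parabola, followed by the plateau $d(2-\xi)^2/8\xi$. For compressible flow, the tracer exponents are known formally to first and second order in $\xi$ (Gawędzki and Vergassola, 2000; Antonov and Honkonen, 2001).

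On the rigorous side, Le Jan and Raimond (2002) constructed the Lagrangian flows, Hakulinen (2003) bounded the incompressible correlation functions, and Drivas *et al.* (2025) found the sharp second-order regularity. Bagnara and Pappalettera (2026) found a sharp threshold at higher orders for rough initial data, which does not concern steady states. Armstrong and Zahedi (2026) proved anomalous scaling in frozen incompressible flows with a small Hurst exponent. Like us, they compare the problem with a product of random matrices.

The result of this paper is the following. I know of no earlier derivation of (3), even a heuristic one.

**Theorem.** *Fix $0<\xi<2$, $0<\wp\le1$ and $M<\infty$, and choose any steady state in each dimension. Then*

$$\lim_{d\to\infty}\ \sup_{0<p\le Md}\big|\zeta_p/d-\mathcal Z(p/d)\big|=0,$$

*where*

$$\mathcal Z(\nu)=\frac{\sqrt{1+\xi\wp\,[(2-\xi)\nu-\xi(1+\wp)\nu^2]}-1}{\xi\wp}\quad\text{for}\quad\nu\le\nu_c=\frac{2-\xi}{2\xi(1+\wp)},\tag{3}$$

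$$\mathcal Z(\nu)=\frac1{\xi\wp}\Bigg[\sqrt{1+\frac{\wp(2-\xi)^2}{4(1+\wp)}}-1\Bigg]\quad\text{for}\quad\nu\ge\nu_c.\tag{4}$$

As $\wp\to0$, these expressions tend to those of Balkovsky and Lebedev. Their picture of two clouds of particles also suggests why (3) should hold. Let $R$ be the radius of two nearby clouds and $mR$ the distance between their centers. In a suitable time, $\ln R$ diffuses with drift $1$ and variance $\xi\wp/d$. Independently, $\ln m$ diffuses with drift $-(2-\xi)/2$ and variance $\xi(1+\wp)/d$. The mean of $m^{\nu d}R^{\mathcal Zd}$ is conserved precisely on the ellipse (3).

This picture is not a proof. In a compressible flow, a displacement creates a difference between the two radii, which feeds back on the displacement. Moreover, the errors must stay under control across infinitely many scales at fixed $d$. Chapter II constructs a cloud that includes the feedback. Chapter III shows that averaging any steady state over this cloud gives an approximate integral of motion, and deduces the Theorem.

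## II. Particles in a high-dimensional flow

Throughout, $d$ is large and

$$\alpha=\frac\xi2,\qquad\bar\alpha=1-\alpha,\qquad c=\frac{\xi(\wp d-1)}{d-1+\xi-\wp\xi},\qquad\Gamma=2\alpha+c.$$

Thus $0<c\le2\alpha$ and $c\to\xi\wp$. Constants $C$ are independent of $d$ unless written $C_d$. For matrices, $|\cdot|$ is the Hilbert–Schmidt norm and $|\cdot|_{\rm op}$ the operator norm.

### A. A Lagrangian cloud

The *common noise* consists of three independent Brownian motions: a matrix $\sigma$, a pair of vectors $(b,b^*)$ and a scalar $\beta$. Their covariances per unit time are $1/d$ times

$$\sigma_{ik}\sigma_{jl}:\ 2\alpha\,\delta_{ij}\delta_{kl}+c\,\delta_{il}\delta_{jk},\qquad\beta\beta:\ c\bar\alpha(1+\bar\alpha),$$

$$b_ib_j:\ 2\alpha\bar\alpha\,\delta_{ij},\qquad b_ib^*_j\ \text{ and }\ b^*_ib^*_j:\ c\bar\alpha\,\delta_{ij}.$$

These are positive semidefinite because $0<c\le2\alpha$.

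The *individual noise*, independent of the common one, consists of a standard Brownian motion $B$ and Gaussian vectors $Y_0\sim N(0,I/d)$ and $y\sim N(0,I)$, all independent. Put $\varkappa=2\bar\alpha/d$ and $a=1-\sqrt{1-c/2}$. Let $\gamma\ge0$ be a bounded parameter, fixed in Sect. III.A. The cloud is

$$X_t=Y_t+P_t+Q_t+d^{-2}y,$$

where, in the Itô sense,

$$\begin{aligned}
\mathrm dY&=(\mathrm d\sigma-\mathrm dt)Y+\sqrt\varkappa\,\mathrm dB,\\
\mathrm dP&=(\mathrm d\sigma-\mathrm dt)P+\hat\rho\,\mathrm db,\\
\mathrm dQ&=(\mathrm d\sigma-\mathrm dt)Q+Y\,\mathrm d\lambda,\\
\mathrm d\lambda&=(Y+P)\cdot\mathrm db^*+\hat\rho\,(\mathrm d\beta-\gamma\,\mathrm dt)-a\sqrt\varkappa\,Y\cdot\mathrm dB,\\
\mathrm d\hat\rho&=-2\bar\alpha\hat\rho\,\mathrm dt+Y\cdot\mathrm d\sigma\,Y+\sqrt\varkappa\,Y\cdot\mathrm dB+\mathrm d\lambda,
\end{aligned}\tag{5}$$

with $P_0=Q_0=0$ and $\hat\rho_0=(|Y_0|^2-1)/2$. Here $Y$ is a Gaussian cloud in a linear isotropic flow (Le Jan, 1985), continually rescaled to unit radius. The terms $P$ and $Q$ shift and dilate its spherical layers. The scalar $\hat\rho$ will track $\rho=(|X|^2-1)/2$.

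An overline denotes the average over the individual noise, and $\mathbb E$ the average over the common noise. We use the norms

$$\|V\|=\big(\overline{|V|^2}\big)^{1/2},\qquad\|V\|_w=\sup_{|e|=1}\|e\cdot V\|,\qquad\|V\|_q=(\mathbb E\|V\|^q)^{1/q}.$$

Given the common noise, the variables in (5) are *polynomials* of degree at most three in the individual noise, meaning that they lie in the Wiener chaoses of order at most three.

We use three standard facts; see Janson (1997) for the first two.

1. For Hilbert-valued polynomials of bounded degree, all moment norms are equivalent, with constants independent of the dimension. In particular, $\|VV'\|\le C\|V\|\|V'\|$.
2. On polynomials of degree at most $n$, the Gaussian gradient $\nabla_z$ and its adjoint $\nabla_z^*u=z\cdot u-\nabla_z\cdot u$ have norms at most $\sqrt{n+1}$. The Gaussian Poincaré inequality holds with constant one.
3. The supremum of a seminorm on the unit sphere is at most twice its maximum over a fixed net of $5^d$ points. Taking this supremum inside $\|\cdot\|_q$ thus costs a factor $2\cdot5^{d/q}$.

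### B. Growth of moments

The feedback between displacement and radius is described by the following linear equation for $V=(x,\mu)\in\mathbb R^d\times\mathbb R$:

$$\mathrm dV=\mathrm d\Xi\,V\equiv\Big((\mathrm d\sigma-\mathrm dt)x+\mu\,\mathrm db,\ \ x\cdot\mathrm db^*+\mu\,[\mathrm d\beta-(2\bar\alpha+\gamma)\mathrm dt]\Big).$$

The drift of $|V|^2$ is

$$-2\bar\alpha|x|^2+(2\alpha\bar\alpha-4\bar\alpha-2\gamma)\mu^2+O(|V|^2/d)\le(-2\bar\alpha+C/d)|V|^2.\tag{6}$$

The variance of $V\cdot\mathrm d\Xi\,V$ per unit time is

$$\frac1d\Big[\Gamma|x|^4+\bar\alpha(2\alpha+3c)|x|^2\mu^2+c\bar\alpha(1+\bar\alpha)\mu^4\Big]\le\frac\Gamma d|V|^4,\tag{7}$$

again because $c\le2\alpha$. To leading order, both bounds are attained at $\mu=0$. This is why the feedback will not change the growth rates

$$\Lambda_q=-\bar\alpha+\frac{\Gamma q}{2d}.$$

Now add to $\mathrm d\Xi\,V$ a source $A_0\,\mathrm dt+A_1\mathrm dw+A_2\,\mathrm dB$, where $w$ is a standard Brownian motion generating the common noise. Set

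$$[A_1]=\sup_{|e|=1}\|A_1e\|,\qquad s_q^2=\|A_1\|^2+\|A_2\|^2+q[A_1]^2.$$

For $\delta>0$, $2\le q\le kd$ and $\Lambda=\Lambda_q+\delta$, we have

$$\|V_t\|_q\le e^{\Lambda t}\|V_0\|_q+\int_0^te^{\Lambda(t-u)}\|A_0\|_q\,\mathrm du+C_{k,\delta}\Big(\int_0^te^{2\Lambda(t-u)}\|s_q\|_q^2\,\mathrm du\Big)^{1/2}.\tag{8}$$

To see this, apply Itô's formula to $\|V\|^q$. The estimate (7) survives the individual average by Minkowski's inequality. Young's inequality for the cross terms and Hölder's inequality give

$$\frac{\mathrm d}{\mathrm dt}\|V\|_q^2\le2\Lambda\|V\|_q^2+2\|V\|_q\|A_0\|_q+C_{k,\delta}\|s_q\|_q^2.$$

Treating the initial condition, the drift source and the noise source separately yields (8).

The same proof applies to matrices with columns $V$, and to the equations in which $\mathrm d\Xi$ is replaced by $\mathrm d\sigma-\mathrm dt$ or by $-2\bar\alpha\,\mathrm dt$. An extra linear drift of operator norm at most $K$ adds $K$ to $\Lambda$.

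We call $\|A_0\|+s_d$ the *size* of the source. For polynomial vectors $u,u'$, the covariances above give these bounds, up to constants:

| Source | Size |
|---|---|
| $\mathrm db,\ \mathrm d\beta,\ \sqrt\varkappa\,\mathrm dB$ | $1$ |
| $\mathrm d\sigma\,u$ | $\Vert u\Vert$ |
| $u\cdot\mathrm db,\ u\cdot\mathrm db^*$ | $\Vert u\Vert_w$ |
| $\sqrt\varkappa\,u\cdot\mathrm dB$ | $d^{-1/2}\Vert u\Vert$ |
| $u\cdot\mathrm d\sigma\,u',\ u'\cdot\mathrm d\sigma\,u$ | $\Vert u\Vert_w\Vert u'\Vert$ |

Multiplying a source by a polynomial $V$ multiplies its size by at most $C\|V\|$.

### C. Geometry of the cloud

Write $V\prec\eta$, or $V=O_\prec(\eta)$, if for every $k\ge1$ there is a $C_k$ with $\|V_t\|_{kd}\le C_ke^{C_kt}\eta$ for all $t\ge0$. Such bounds on polynomials may be multiplied.

Let $W_{t,u}$ be the evolution matrix of $\mathrm d\sigma-\mathrm dt$. Its inverse transpose is driven by $-\mathrm d\sigma^T$, which has the law of $\mathrm d\sigma$, and by a bounded drift. So (8) and the net give $|W_{t,u}^{\pm1}|_{\rm op}\prec1$. The covariance

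$$\Sigma=\overline{YY^T}=\frac1dW_{t,0}W_{t,0}^T+\varkappa\int_0^tW_{t,u}W_{t,u}^T\,\mathrm du\tag{9}$$

therefore satisfies $|\Sigma|_{\rm op}\prec1/d$. Hence $\|Y\|_w\prec d^{-1/2}$ and $Y\prec1$.

The pair $(P,\hat\rho)$ solves the $\Xi$-equation with a source of size $\prec d^{-1/2}$. The scalar $|Y|^2-1$ solves the equation with damping $2\bar\alpha$ and a source of the same size. Applying (8) to these, and then to $Q$, gives

$$P,\quad\hat\rho,\quad|Y|^2-1,\quad\text{size of }\mathrm d\lambda,\quad Q,\quad\|X\|_w\ \prec\ d^{-1/2}.\tag{10}$$

Since $(1-a)^2=1-c/2$, the terms $\pm c\bar\alpha YY^T/d$ produced by $b^*$ and by $B$ cancel in the covariance of $\mathrm dX$. Per unit time, that covariance is

$$\mathcal A=\frac1d\big[(2\bar\alpha+2\alpha|X|^2)I+cXX^T\big]+O_\prec(d^{-3/2}).\tag{11}$$

We also need three sharper bounds:

$$\|Q\|_w\prec\frac1d,\qquad\sup_{|A|=1}\|X\cdot AX-\mathrm{tr}\,A\Sigma\|\prec\frac1d,\qquad\rho-\hat\rho\prec\frac1d.\tag{12}$$

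For the first, write $Q_t=W_{t,0}\int_0^tW_{u,0}^{-1}Y\,\mathrm d\lambda$. Along any fixed direction the integrand has size $\prec1/d$, and the net applies.

The second holds for $Y$, because $\|Y\cdot AY-\mathrm{tr}\,A\Sigma\|\le\sqrt2\,|\Sigma|_{\rm op}$. Replacing $Y$ by $X$ costs at most $C(\|X\|_w+\|Y\|_w)\|X-Y\|$.

For the third, drop $d^{-2}y$ from $X$, which changes $\rho$ by $O_\prec(d^{-3/2})$. Itô's formula and (11) give

$$\begin{aligned}\mathrm d(\rho-\hat\rho)={}&-2\bar\alpha(\rho-\hat\rho)\,\mathrm dt+(X\cdot\mathrm d\sigma X-Y\cdot\mathrm d\sigma Y)+\sqrt\varkappa\,(X-Y)\cdot\mathrm dB\\&+\hat\rho\,X\cdot\mathrm db+(X\cdot Y-1)\,\mathrm d\lambda+O_\prec(1/d)\,\mathrm dt.\end{aligned}$$

Every source here has size $\prec1/d$.

### D. Memory of an initial displacement

Fix a unit vector $e$, and put $\partial_e=e\cdot\nabla_{Y_0}$. Define

$$m=\partial_eY=W_{t,0}e,\qquad Z=\partial_eX=m+\partial_eP+\partial_eQ.$$

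The length $|m|$ is a geometric Brownian motion, and $\|m_t\|_q=e^{(\Lambda_q+O(1/d))t}$.

**i) Upper bound.** The pair $V=(m+\partial_eP,\partial_e\hat\rho)$ solves the $\Xi$-equation from $(e,e\cdot Y_0)$. Its source, in the last component, is

$$Y\cdot(\mathrm d\sigma+\mathrm d\sigma^T)m+(1-a)\sqrt\varkappa\,m\cdot\mathrm dB,$$

of size $\prec d^{-1/2}$. Next, $\partial_eQ$ has the source $m\,\mathrm d\lambda+Y\,\mathrm d\partial_e\lambda$. Its size is at most $C\|V\|+O_\prec(d^{-1/2})$, because $\|Y\|=1+O_\prec(d^{-1/2})$. Two applications of (8) give, for $q\le kd$,

$$\|Z_t\|_q\le C_{k,\delta}\,e^{(\Lambda_q+\delta)t}+C_{k,\delta}\,e^{C_{k,\delta}t}d^{-1/2}.\tag{13}$$

**ii) The dominant realizations.** Let $p/d\to\nu\in(0,\nu_c)$, and tilt the law of the common noise by $|m_t|^p/\mathbb E|m_t|^p$. We claim that there is a constant $L_0$ such that, for $1\le t\le\frac1{10}\ln d$, the event

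$$d\,|\Sigma|_{\rm op}\le L_0,\qquad\sqrt d\,\|X-Y\|\le L_0,\qquad\|Z-m\|\le d^{-1/4}|m|\tag{14}$$

has tilted probability at least $1/2$.

By Girsanov's theorem, the tilt only adds the drift $(\Gamma p/d)\,mm^T/|m|^2$ to $\sigma$. Since $\bar\alpha/\Gamma\to\nu_c$, the new rate $\Lambda_q+\Gamma p/d$ stays below a negative constant for $q\le\delta'd$, with $\delta'$ small. Thus (8) and the net bound the tilted moments of $|W_{t,u}|_{\rm op}$ by a decaying exponential of $t-u$. By (9), every fixed moment of $d|\Sigma|_{\rm op}$ is bounded uniformly in $t$.

Now use (8) with fixed $q$, where $s_q\le C(\|A_1\|+\|A_2\|)$. Apply it successively to $(P,\hat\rho)$, $Q$, $(\partial_eP,\partial_e\hat\rho)$ and $\partial_eQ$. At each step the initial condition and the source, including the Girsanov drift, are $O(d^{-1/2})$ in all fixed moments, uniformly in time. So are the solutions. Finally, $|m_t|\ge e^{-t}\ge d^{-1/10}$ with tilted probability tending to one. Markov's inequality gives (14).

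### E. Smoothing by the recent noise

The tracer is rough, so we must be able to integrate by parts over the cloud. Set

$$T=\vartheta\ln d,\qquad\epsilon=d^{-\tau},$$

with constants $0<\vartheta,\tau<1/20$, and fix $1\le t\le T$. For $u\in[t-\epsilon,t]$, write $W_u=W_{u,t-\epsilon}$, $\phi_u=(u-t+\epsilon)/\epsilon$ and $Y_*=Y_{t-\epsilon}$. With integrals over this interval, define

$$H=\int W_u^TW_u\,\mathrm du,\qquad z=H^{-1/2}\int W_u^T\,\mathrm dB_u.$$

Given the common noise, $z$ is a standard Gaussian vector. Let $\mathcal F$ be generated by the part of $(Y_0,B)$ orthogonal to $z$.

Call a realization of the common noise and of $\mathcal F$ *regular* if, conditionally on it,

$$X_t=x_*+G\,(z+h(z))+d^{-2}y.\tag{15}$$

Here the singular values of $G$ are within a fixed factor of $\sqrt{\epsilon/d}$, and $h$ is a centered polynomial of degree at most three with $\|\nabla h\|_{L^2(z)}\le Cd^{-\tau/4}$. We claim that, for each $k$ and all $\vartheta$ below a threshold depending on $k$ but not on $\tau$,

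$$\|\mathbf 1_{\rm irregular}\|_{kd}\le Cd^{-5}.\tag{16}$$

Let $\partial$ be the derivative with respect to $e'\in\mathbb R^d$ under the shift $\mathrm dB\to\mathrm dB+W_ue'\,\mathrm du/(\epsilon\sqrt\varkappa)$. Then $\nabla_zX=(\partial X)G_0$, where $G_0=\epsilon\sqrt\varkappa\,H^{-1/2}$. Differentiating (5) gives $\partial Y=\phi W$ and

$$\begin{aligned}\mathrm d\partial\lambda&=\mathrm db^{*T}(\phi W+\partial P)+\partial\hat\rho\,(\mathrm d\beta-\gamma\,\mathrm du)-a\sqrt\varkappa\,\phi\,\mathrm dB^TW-aY^TW\,\mathrm du/\epsilon,\\ \mathrm d\partial\hat\rho&=-2\bar\alpha\,\partial\hat\rho\,\mathrm du+\phi\big[Y^T(\mathrm d\sigma+\mathrm d\sigma^T)+\sqrt\varkappa\,\mathrm dB^T\big]W+Y^TW\,\mathrm du/\epsilon+\mathrm d\partial\lambda.\end{aligned}$$

Also $\partial Q_t=\bar\lambda W_t+Q_2$, with $\bar\lambda=\int\phi\,\mathrm d\lambda$ and $\mathrm dQ_2=(\mathrm d\sigma-\mathrm du)Q_2+Y\,\mathrm d\partial\lambda$.

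Condition on the common noise up to time $t-\epsilon$, and suppose that $\|Y_*\|\le2$. Then (8) gives the following estimates in turn. They hold in every norm $\|\cdot\|_{k'd}$, with constants *independent of $t$*.

- $|W_u-I|_{\rm op}$, $|H/\epsilon-I|_{\rm op}$ and $Y_u-Y_*$ are $O(\sqrt\epsilon)$.
- The pair $(\partial P,\partial\hat\rho)$ has a noise source of size $O(1)$ and a drift source $O(1/\epsilon)$. It is therefore $O(1)$, and so is $\partial\bar\lambda$.
- $\partial P=O(\sqrt\epsilon)$, since its own source $\mathrm db\,\partial\hat\rho$ has size $O(1)$.
- $Q_2+a\phi\,Y_*Y_*^T=O(\sqrt\epsilon)$. Its source has size $O(1)$, apart from the drift $a(Y_*Y_*^T-YY^TW)/\epsilon=O(\epsilon^{-1/2})$.

Thus

$$\partial X_t=(1+\bar\lambda)W_t-aY_*Y_*^T+E,\qquad E=O(\sqrt\epsilon).$$

Consider the event that the norms $\|\cdot\|$ of the six quantities

$$|W_t-I|_{\rm op},\quad|H/\epsilon-I|_{\rm op},\quad E,\quad\sqrt\epsilon\,\partial\bar\lambda,\quad\bar\lambda,\quad|Y_*|^2-1$$

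are all at most $d^{-\tau/3}$. Its complement has probability $O(d^{-5kd})$. For the last two quantities, use (10) in the norm $\|\cdot\|_{20kd}$ and take $\vartheta$ small. This also covers the condition $\|Y_*\|\le2$. For the first four, take $k'$ large.

On this event, let $\bar\lambda_0$ be the conditional mean of $\bar\lambda$ given $\mathcal F$. The Poincaré inequality gives $\|\bar\lambda-\bar\lambda_0\|\le Cd^{-1/2-\tau/3}$. Hence $\partial X_t=N_0+N_1$, where

$$N_0=(1+\bar\lambda_0)W_t-aY_*Y_*^T$$

is $\mathcal F$-measurable and $\|N_1\|\le Cd^{-\tau/3}$. By the equivalence of moments, $|\bar\lambda_0|$, $\big||Y_*|^2-1\big|$ and $\|N_1\|_{L^2(z)}$ are at most $d^{-\tau/4}$, except with individual probability $O(d^{-10})$. Then $N_0^{\pm1}$ are bounded, because $1-a\ge\sqrt{\bar\alpha}$. So (15) holds with $G=N_0G_0$ and $\nabla h=G^{-1}N_1G_0$. This proves (16).

## III. Passive tracer

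By Hölder's inequality and the finiteness of all moments, $\zeta_p$ is concave and nondecreasing in $p$. The function $S_p^{1/p}$ is subadditive, and it is nonzero by (2). Hence

$$2\bar\alpha\le\zeta_p\le p\quad\text{for }p\ge2.$$

Isotropy also gives $S_p(r')\le2^pS_p(r)$ for $r'\le2r$.

Until the last paragraph of Sect. III.D, $p$ is even and $p/d\to\nu\in(0,\nu_c)$. We choose the unit of time so that (1) becomes

$$D(r)=\frac1d\Big[2(1+x)^\alpha I+c(1+x)^{-\bar\alpha}rr^T\Big],\qquad x=\frac{|r|^2}2-1.\tag{17}$$

### A. Averaging over scales

We first make the steady state almost scale invariant. Put

$$\zeta=\zeta_p+\bar\alpha/2,\qquad\gamma=c\bar\alpha\zeta/d.$$

For a functional $\Psi$ of the increments of $\theta$, define

$$\langle\Psi\rangle=\frac1{\mathcal N}\int e^{-\zeta s-\bar\alpha|s-s_0|}\;\mathbf E\,\Psi\big(\theta(e^s\,\cdot)\big)\,\mathrm ds,\qquad\|\Psi\|_*=\langle|\Psi|^p\rangle^{1/p}.$$

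This is an integral against a positive, homogeneous and isotropic measure of infinite mass. Increments have finite norm because $\zeta-\bar\alpha<\zeta_p$.

Let $\theta_{[S]}$ be the convolution of $\theta$ with the centered Gaussian density of covariance $S$, and put

$$n(\ell)=\|\nabla\theta_{[\ell^2I/d]}(0)\|_*.$$

We choose $\mathcal N$ so that $n(1)=1$. No constant below depends on $s_0$.

Convolution is a contraction, and the logarithmic derivative of the weight is $-\zeta\pm\bar\alpha$. Therefore

$$n(\ell)\ \text{is nonincreasing},\qquad\ell^{\,1-\bar\alpha/2p}\,n(\ell)\ \text{is nondecreasing}.\tag{18}$$

Gaussian integration by parts gives $\|\nabla\cdot\nabla\theta_{[uI]}\|_*\le\sqrt{2d/u}\;n(\sqrt{ud/2})$. Integrating the heat equation yields $\|\theta-\theta_{[I/d]}\|_*\le2\int_0^1n(\ell)\,\mathrm d\ell\le Cd$. Thus

$$\|\theta(r)-\theta(0)\|_*\le Cd+|r|.\tag{19}$$

In particular, $\mathcal N\ge e^{-\zeta s_0}S_p(e^{s_0})/C_d$. Since $\zeta>\zeta_p$, we can make $\mathcal N$ arbitrarily large by the choice of $s_0$.

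We now probe the field, taken independent of both noises, with the cloud. Let $f=d\,e\cdot Y_0$, so that $\|f\|=\sqrt d$. Integration by parts in $Y_0$ gives

$$F\equiv\overline{f\,\theta(X_t)}=\overline{Z_t\cdot\nabla\theta(X_t)}.\tag{20}$$

Primes will denote an independent copy of the individual noise, with the same common noise. For a vector $u$, a matrix $A$ and a matrix kernel $R$ depending on both copies, set

$$\ell_1[u]=\overline{fu\cdot\nabla\theta(X)},\qquad\ell_2[A]=\overline{fA:\nabla\nabla\theta(X)},\qquad\mathcal B[R]=\overline{ff'\,\nabla\theta(X)\cdot R\,\nabla\theta(X')}.$$

Derivatives are defined by integration by parts in $y$ and $y'$. In particular, $F=\int\mu\theta$ for a Schwartz function $\mu$ whose $L^1$ and $L^\infty$ norms are at most $C_d$.

Three relations hold for each realization of the common noise.

**i) Translations.** Differentiate $\langle F^{p-1}\,\overline{fA\nabla\theta(X)}\rangle$ under translations of $\theta$ and take the trace. For a symmetric $A$ depending on one copy only, this gives

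$$(p-1)\langle F^{p-2}\mathcal B[A]\rangle=-\langle F^{p-1}\ell_2[A]\rangle.\tag{21}$$

**ii) Dilations.** The $s$-derivatives of $F$ and $\ell_1[u]$ are $\ell_1[X]$ and $\ell_1[u]+\ell_2[uX^T]$. Integrating by parts in $s$, we get

$$p\langle F^{p-1}\ell_1[X]\rangle=(\zeta+O(1))\langle F^p\rangle,\tag{22}$$

$$(p-1)\langle F^{p-2}\mathcal B[uX'^T]\rangle=\big\langle F^{p-1}(\zeta\ell_1[u]-\ell_2[uX^T])\big\rangle+O\big(\langle|F^{p-1}\ell_1[u]|\rangle\big).\tag{23}$$

**iii) Hopf equation.** Test (2), written for $\theta(e^s\cdot)$, against $\mu^{\otimes p}$. With $D=D(X-X')$, the result is

$$\mathbf E\big[F^{p-2}\mathcal B[D]\big]=\mathbf EF^{p-2}\;e^{2\bar\alpha s}\!\iint\mu(r)\mu(r')\,\Phi\big(e^s(r-r')\big)\,\mathrm dr\,\mathrm dr'.$$

The factor multiplying $\mathbf EF^{p-2}$ lies between $0$ and $C_d\min(e^{2\bar\alpha s},1)$. By Hölder's inequality,

$$0\le\langle F^{p-2}\mathcal B[D]\rangle\le\Pi\,\langle F^p\rangle^{1-2/p},\tag{24}$$

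where $\Pi=C_d\,\mathcal N^{-2/p}$ if $\zeta<p\bar\alpha$, and $\Pi=\infty$ otherwise.

### B. The gradient seen by the cloud

For $1\le t\le T$, we construct a functional $\Omega\ge0$ of the field and the common noise such that, for polynomials of bounded degree,

$$\big|\overline{u\cdot\nabla\theta(X)}\big|\le C\|u\|\,\Omega,\qquad\big|\overline{A:\nabla\nabla\theta(X)}\big|\le C\sqrt{d/\epsilon}\;\|A\|\,\Omega,\tag{25}$$

$$\big\|\,\|\Omega\|_*\big\|_{kd}\le C\epsilon^{-1/2}.\tag{26}$$

The method is Gaussian interpolation, as in the Malliavin–Stein approach (Nourdin and Peccati, 2012).

Fix a regular realization, and for now average only over $z$ and $y$. Put

$$J=\nabla h,\qquad\tilde z=z+h+d^{-2}G^{-1}y,\qquad\psi(\cdot)=\theta(x_*+G\,\cdot),$$

so that $\theta(X)=\psi(\tilde z)$. With an integer $j_0\ge8/\tau$, define

$$\mathcal Du=\nabla_z^*\sum_{j<j_0}(-J)^ju+d^2\,\nabla_y^*\big(G(-J)^{j_0}u\big).$$

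The identity $I=(I+J)\sum_{j<j_0}(-J)^j+(-J)^{j_0}$ and the facts of Sect. II.A give

$$\overline{u\cdot\nabla\psi(\tilde z)}=\overline{\mathcal Du\;\psi(\tilde z)},\qquad\overline{\mathcal Du}=0,\qquad\|\mathcal Du\|\le C\|u\|.\tag{27}$$

Let $\Psi$ be a centered polynomial, and put $\psi^\eta=\psi_{[(1-\eta^2)I]}$ for $0\le\eta\le1$. The heat equation and (27) give

$$\frac{\mathrm d}{\mathrm d\eta}\,\overline{\Psi\,\psi^\eta(\eta\tilde z)}=\sum_i\overline{\big(\Psi\tilde z_i-\mathcal D(\Psi e_i)\big)\,(\nabla_i\psi^\eta)(\eta\tilde z)}.$$

The large term $\Psi z_i$ cancels in the bracket. What remains is $\Psi(h+d^{-2}G^{-1}y)_i+\nabla_{z_i}\Psi$, together with terms containing $J$. This vector has norm at most $C\|\Psi\|$, since $\|h\|\le\|J\|$. The average vanishes at $\eta=0$, so

$$\big|\overline{\Psi\,\psi(\tilde z)}\big|\le C\|\Psi\|\,|G|_{\rm op}\,\omega,\qquad\omega=\int_0^1\big\|\nabla\theta_{[(1-\eta^2)GG^T]}(x_*+\eta G\tilde z)\big\|\,\mathrm d\eta.$$

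Using (27) once or twice, and then this bound, gives the conditional version of (25) with $\omega$ in place of $\Omega$. Minkowski's inequality, homogeneity and (18) give

$$\|\omega\|_*\le\int_0^1n\big(C^{-1}\sqrt{\epsilon(1-\eta^2)}\big)\,\mathrm d\eta\le C\epsilon^{-1/2}.$$

For an irregular realization, integrate by parts in $y$ alone and take $\omega=d^4\|\theta(X)-\theta(X-d^{-2}y)\|$. Then $\|\omega\|_*\le Cd^5$ by (19).

Finally, let $\Omega$ be the root mean square of $\omega$ over $\mathcal F$. The Cauchy–Schwarz inequality gives (25), and (16) gives (26).

### C. A statistical conservation law

Define

$$U_t=(\mathbb E\langle F^p\rangle)^{1/p},\qquad\Theta=\frac1p\Big(\zeta+\frac{c\,\zeta^2}{2d}\Big).$$

We show that $e^{\Theta t}U_t$ is conserved up to pumping and a small error. Precisely, for small $\vartheta$ and $1\le t\le T$,

$$\frac{\mathrm d}{\mathrm dt}U^2=-2\Theta\,U^2-\mathcal I+O(d^{-1/4}),\qquad0\le\mathcal I\le p\,\Pi.\tag{28}$$

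Call a contribution to $\frac{\mathrm d}{\mathrm dt}\mathbb E\langle F^p\rangle$ *negligible* if it is at most

$$Cp\,e^{Ct}\epsilon^{-1}d^{-1/2}\,(U^{p-2}+U^{p-1}+U^p),$$

with the constant in the exponent independent of $\tau$.

By (25), on polynomials of any fixed degree, $\ell_1[u]=\overline{g\cdot u}$ for a polynomial vector $g$ with $\|g\|\le C\sqrt d\,\Omega$. For polynomial kernels, therefore, $\mathcal B[R]=\overline{g\cdot Rg'}$. Also $|\ell_2[A]|\le Cd\,\epsilon^{-1/2}\|A\|\,\Omega$.

By Hölder's inequality and (26), a kernel $R$ makes a negligible contribution $\binom p2\mathbb E\langle F^{p-2}\mathcal B[R]\rangle$ in three cases:

- **(a)** its bilinear form on polynomials has norm $\prec d^{-5/2}$;
- **(b)** it is symmetric, depends on one copy, and is $\prec d^{-3/2}$, by (21);
- **(c)** it equals $uX'^T$ or $Xu'^T$ with $u\prec d^{-2}$, by (23).

**i) Expansion of the velocity covariance.** For $r=X-X'$, we have

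$$x=\rho+\rho'-X\cdot X'\prec d^{-1/2},\qquad-rr^T=XX'^T+X'X^T-XX^T-X'X'^T.$$

Expand the powers of $1+x$ in (17) to a fixed order $n_0$. The entries of the remainder and of its first two $r$-derivatives are at most $C|x|^{n_0-1}(|r|^{-2}+|r|^4)$. Integrate by parts in $y,y'$, and use (19) and $\overline{|r|^{-8}}\le d^{16}$. The cost is a power of $d$ independent of $n_0$, while the gain is $d^{-(n_0-1)/2}$. So the remainder is negligible for a large absolute constant $n_0$. The terms of orders $3$ to $n_0$ are of type (a).

Four groups of terms remain, each with the prefactor $1/d$.

*Terms with $x^2I$ or $x^2XX'^T$.* Write

$$x^2=2\rho\rho'+\chi+\chi'-2(\rho+\rho')\,X\cdot X'+(XX^T-\Sigma):(X'X'^T-\Sigma),$$

where $\chi=\rho^2+X\cdot\Sigma X-\frac12\mathrm{tr}\,\Sigma^2\prec1/d$. By (10) and (12), the last two scalar kernels have operator norms $\prec d^{-3/2}$ and $\prec d^{-2}$. They act on the components of $g$, or on $g\cdot X$, and give type (a). The terms $\chi I$ and $\chi XX'^T$ give types (b) and (c). Only $2\rho\rho'$ survives.

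*Terms with $X'X^T$.* By independence, $\|(g\cdot X')(g'\cdot X)\|\le C\|X\|_w^2\|g\|^2$. Any extra factor of $x$ therefore gives type (a).

*Terms with $XX^T$, and their mirror images.* In the same way, $x^2XX^T$ gives type (a). The term $\rho XX^T$ gives type (b). By (12), $(X\cdot X')XX^T$ may be replaced by $X(\Sigma X')^T$ with an error of type (a), and the latter gives type (c). Of $xXX^T$, only $\rho'XX^T$ survives.

*All other terms* are kept as they are.

Up to negligible kernels, we obtain

$$-D\simeq K-\tfrac12(A+A')+uX'^T+Xu'^T,\tag{29}$$

with

$$A=\frac1d\big[(2\bar\alpha+2\alpha|X|^2)I+2cXX^T\big],\qquad u=\frac cd\Big(\frac12-\bar\alpha\rho\Big)X,$$

$$\begin{aligned}d\cdot K={}&2\alpha\,(X\cdot X')\,I+cX'X^T+2\alpha\bar\alpha\,\rho\rho'I+c\bar\alpha\,(\rho'XX^T+\rho X'X'^T)\\&+c\bar\alpha\,\big[X\cdot X'+(1+\bar\alpha)\rho\rho'\big]XX'^T.\end{aligned}$$

**ii) Comparison with the cloud.** The kernel $K$ is exactly the covariance, between the two copies, of

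$$\mathrm d\sigma\,X+\rho\,\mathrm db+X\,(X\cdot\mathrm db^*+\rho\,\mathrm d\beta).\tag{30}$$

In the norm $[\,\cdot\,]$ of Sect. II.B, this noise is $\prec1/d$. Apart from terms containing $d^{-2}y$, it differs from the common noise in $\mathrm dX$ by

$$(\rho-\hat\rho)\,\mathrm db+(X-Y)(X\cdot\mathrm db^*)+Y(Q\cdot\mathrm db^*)+(\rho X-\hat\rho Y)\,\mathrm d\beta.$$

By (10) and (12), the whole difference is $\prec d^{-3/2}$ in that norm. So $K$ differs from the covariance $\mathcal K$ of $\mathrm dX$ and $\mathrm dX'$ by a kernel of type (a).

Apply (21) and (23) to the other terms of (29). Up to a negligible error, their contribution is

$$p\,\mathbb E\big\langle F^{p-1}\big(\tfrac12\ell_2[A-2uX^T]+\ell_1[\zeta u]\big)\big\rangle.$$

By (11), $A-2uX^T=\mathcal A+O_\prec(d^{-3/2})$. The drift of $X$ is $\mathcal V=-(X-d^{-2}y)-\gamma\hat\rho Y$, and our choice of $\gamma$ gives

$$\zeta u=\mathcal V+\Big(1+\frac{c\,\zeta}{2d}\Big)X+O_\prec(1/d).$$

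Both errors contribute negligibly. On the other hand, Itô's formula reads

$$\frac{\mathrm d}{\mathrm dt}\mathbb E\langle F^p\rangle=\binom p2\mathbb E\langle F^{p-2}\mathcal B[\mathcal K]\rangle+p\,\mathbb E\big\langle F^{p-1}\big(\tfrac12\ell_2[\mathcal A]+\ell_1[\mathcal V]\big)\big\rangle.$$

Using (22) for the leftover multiple of $X$, we find

$$-\binom p2\mathbb E\langle F^{p-2}\mathcal B[D]\rangle=\frac{\mathrm d}{\mathrm dt}U^p+p\,\Theta\,U^p+\text{negligible terms}.$$

By (13), (20), (25) and (26), $U\le Ce^{Ct}\epsilon^{-1/2}$. Multiply the last display by $2U^{2-p}/p$ and use (24). The error is at most $Cd^{-1/2+2\tau+C\vartheta}$, which proves (28).

### D. Scaling exponents

We now compute the decay of $U$ in a second way. Fix a small $\delta>0$. Choose $k$ with $kd\ge(2+1/\delta)p$, then $\vartheta$ small enough, and finally $\tau\le\delta\vartheta$. We claim that, for $1\le t\le T$,

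$$C^{-1}e^{\Lambda_pt}\le U_t\le Cd^{\tau/2}e^{(\Lambda_p+C_0\delta)t},\tag{31}$$

with $C_0$ independent of $\delta$.

For the upper bound, (20) and (25) give $|F|\le C\|Z\|\,\Omega$. Apply Hölder's inequality, (26), and (13) with $q=(1+\delta)p$.

For the lower bound, work on the event (14). Take a constant $L\ge2+2\sqrt{L_0}$ and put $\tilde\theta=\theta_{[L^2I/d-\Sigma]}$. Since convolution is a contraction,

$$\|F\|_*\ge\big\|\overline{Z\cdot\nabla\tilde\theta(X)}\big\|_*.$$

Replacing $Z$ by $m$ costs at most $d^{-1/4}|m|\,n(L/2)$. Replacing $X$ by $Y$ costs at most $C(L_0/L)|m|\,n(L/2)$. Indeed, a shift by $r$ changes the Gaussian density of covariance $L^2I/2d$ by at most $\sqrt{2d}\,|r|/L$ in $L^1$.

What remains is $m\cdot\nabla\theta_{[L^2I/d]}(0)$. By isotropy and the net, its norm is at least $\frac12\,5^{-d/p}|m|\,n(L)$. Moreover, (18) gives $n(L/2)\le2n(L)$ and $n(L)\ge1/L$. So for a large fixed $L$, we have $\|F\|_*\ge|m|/C$ on the event (14). That event carries at least half of $\mathbb E|m|^p$, which proves (31).

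Now integrate (28) from $1$ to $T$. The accumulated error is $O(Td^{-1/4})=o(e^{2\Lambda_pT})$, since $\Lambda_p>-1$ and $\vartheta<1/20$. Using only $\mathcal I\ge0$, we get

$$e^{2\Lambda_pT}\le Cd^\tau e^{-2\Theta T}.$$

As $d^\tau\le e^{\delta T}$, this gives $\Theta\le-\Lambda_p+\delta+o(1)$. For small $\delta$, it follows that $\zeta<p\bar\alpha$.

We may therefore choose $s_0$ so that $p\,\Pi\le d^{-1/4}$. Then (28) and (31) give the opposite inequality,

$$e^{-2\Theta T}\le Cd^\tau e^{2(\Lambda_p+C_0\delta)T}.$$

Since $\delta$ is arbitrary, $\Theta+\Lambda_p\to0$. Explicitly,

$$\frac{\zeta_p}d+\frac{\xi\wp}2\Big(\frac{\zeta_p}d\Big)^2\ \longrightarrow\ \frac{2-\xi}2\,\nu-\frac{\xi(1+\wp)}2\,\nu^2.\tag{32}$$

The nonnegative root is (3).

Monotonicity extends (32) from even to real $p$. For $\nu\ge\nu_c$, it also gives $\liminf\zeta_{\nu d}/d\ge\mathcal Z(\nu_c)$. Concavity bounds $\zeta_{\nu d}$ from above by the line through two points $\nu_1d<\nu_2d<\nu_cd$. Let $d\to\infty$ and then $\nu_1,\nu_2\to\nu_c$. Since $\mathcal Z'(\nu_c)=0$, we get $\limsup\zeta_{\nu d}/d\le\mathcal Z(\nu_c)$, which is (4). Finally, monotone functions converging to a continuous limit converge uniformly on bounded intervals. The Theorem is proved. ∎

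### E. Large deviations of the increments

The Theorem also fixes the probability of a large increment. For $0<h<(2-\xi)/2$,

$$\lim_{d\to\infty}\frac1d\,\liminf_{r\to0}\frac{\ln\mathrm{Prob}\big(|\theta(r)-\theta(0)|>r^h\big)}{\ln r}=\sup_\nu\,[\mathcal Z(\nu)-\nu h]\equiv I(h).$$

Markov's inequality gives one direction. For the other, choose $\nu$ with $\mathcal Z'(\nu)=h-\delta$, put $p=\nu d$, and let $r\to0$ along a sequence realizing $\zeta_p$. Comparison with the moments of orders $(\nu\pm\delta')d$, for small $\delta'$, shows that increments outside $[r^h,r^{h-2\delta}]$ contribute negligibly to $S_p$. The probability is thus at least $r^{\zeta_p-p(h-2\delta)+o(1)}$. Let $d\to\infty$ and then $\delta\to0$.

Maximizing over the ellipse, with the limiting values $c=\xi\wp$ and $\Gamma=\xi(1+\wp)$, gives

$$I(h)=\sqrt{\Big(\frac1c+\frac{\bar\alpha^2}\Gamma\Big)\Big(\frac1c+\frac{h^2}\Gamma\Big)}-\frac1c-\frac{\bar\alpha h}\Gamma.$$

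This is a hyperbola. It becomes the parabola of lognormal statistics only in the limit $\wp\to0$.

## IV. Conclusions

Compressibility enters (32) in two places. It strengthens the fluctuations of stretching, through the factor $1+\wp$. It also makes the radius of a cloud fluctuate, which produces the term quadratic in $\zeta_p$. Both effects lower the exponents. The feedback between displacement and radius is of the same order, but (6) and (7) show that it never raises the growth rate of the moments. For $\xi=4/3$, the plateau in a potential flow is $\frac34(\sqrt{19/18}-1)\,d$, about half the incompressible prediction $d/24$.

The Theorem takes $r\to0$ first and $d\to\infty$ afterwards. It concerns the exponents defined by a lower limit, and it gives no rate of convergence in $d$. For $p\to\infty$ at fixed $d$, it yields only a lower bound on $\zeta_p$. It therefore does not exclude slow growth far beyond the orders proportional to $d$, of the kind proposed by Dombre (2010) for two-dimensional flow.

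## Appendix: Existence of steady states

Put $q=|r|^2$ and $\psi(q)=q^\alpha$. Up to the factor $D_1$, the tensor (1) equals

$$(1-\wp)\big[((d-1)\psi+2q\psi')I-2\psi'rr^T\big]+\wp(d-1)\big[\psi I+2\psi'rr^T\big].$$

Truncate the representation $q^\alpha=C\int_0^\infty(1-e^{-uq})u^{-1-\alpha}\,\mathrm du$ to $1/n<u<n$. The resulting function $\psi_n$ defines a smooth stationary velocity. Let $\kappa_n\to0$ slowly enough that $\psi_n+\kappa_n\ge q^\alpha$ on the support of $\Phi$.

Since $0\le q\psi_n'\le\psi_n$, the longitudinal diffusivity of the pair separation $R_t$ is at most three times the transverse one. Let $\mathcal G(r)$ be the mean of $\int_0^\infty|\Phi(R_t)|\,\mathrm dt$ for initial separation $r$. Integrating its radial equation gives $|\mathcal G'(r)|\le C_d\min(r^{1-\xi},r^{-2})$ for $d\ge7$, uniformly in $n$. The same bound holds for $C_2'$, so $S_2(r)\le C_dr^{2-\xi}$.

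Given the velocity, the stationary tracer is Gaussian. Its variance is the average of $\int_0^\infty\Phi(R_t)\,\mathrm dt$ over the molecular noises. Jensen's inequality and the Markov property give

$$\mathbf E\,\theta^{2k}\le(2k-1)!!\;k!\,(\sup\mathcal G)^k.$$

The laws are therefore tight in $L^2_{\rm loc}$, with all moments bounded. The second derivatives of the truncated tensors converge in $L^1_{\rm loc}$, so the Hopf equations pass to the limit. Every limit point is a steady state in the sense of Chapter I.
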